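\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathsf K}
\newcommand{\D}{\mathsf D}
\newcommand{\E}{\mathsf E}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\eps}{\varepsilon}
\newcommand{\data}{\mathfrak{data}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[$C^1$-estimates with $p$-growth]{$C^1$-estimates for singular and degenerate
nonlocal parabolic equations}
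\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<2/(1-s)$. Locally bounded weak solutions to nonlocal parabolic equations modeled on
the fractional $p$-Laplacian have a continuous spatial gradient, even if their tail is only
integrable in time. In particular, fractional $p$-harmonic functions are of class
$C^{1,\beta}$ for all $1<p<2$ and $0<s<1$. The parabolic result fails for $p>2/(1-s)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with the model case. Let $s\in(0,1)$, $p>1$, and suppose that
\[
\sigma:=2-p(1-s)>0 .
\]
Let $u$ be a weak solution to $\partial_tu+(-\Delta_p)^su=0$ in a neighborhood of
$\overline B_1\times[-1,0]$ with
\[
\sup_{B_1\times(-1,0]}|u|+\int_{-1}^0\int_{\R^N}\frac{|u(x,t)|^{p-1}}{(1+|x|)^{N+sp}}\dd x\dd t\le1 .
\]
We show that $Du$ is continuous and universally bounded in $B_{1/2}\times(-\frac12,0]$.
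Moreover, at every point $(x_1,t_1)$ of this cylinder and for small $\varrho$,
\[
\osc_{B_\varrho(x_1)\times(t_1-\varrho^\sigma,t_1]}Du\lesssim\varrho^\beta
+\int_{t_1-\varrho^{\sigma/2}}^{t_1}\int_{\R^N}\frac{|u(x,t)|^{p-1}}{(1+|x|)^{N+sp}}\dd x\dd t .
\]
The finiteness of the last integral is what gives meaning to the weak formulation. Nothing
else is assumed about the solution far away.

The study of this minimal tail condition goes back to Kassmann and Weidner \cite{KW}, who
proved local boundedness for linear equations and showed that H\"older continuity can fail.
Liao \cite{Liao-mod} then obtained a modulus of continuity for solutions. Recently,
B\"ogelein, Liao and Stanko \cite{BLS} reached the gradient: for nonlinear equations with
\emph{linear growth}, that is $p=2$, they proved the two estimates above. Under stronger
assumptions on the tail, H\"older estimates for the gradient of such equations were known from
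\cite{CCV,DKLN}.

For $p\ne2$ the gradient theory has so far concerned tails that are bounded in time. Lipschitz
estimates were obtained by Biswas and Topp \cite{BT} for the elliptic equation. In the
parabolic case they are due to Jesus, Sobral and Urbano \cite{JSU} for $2<p<2/(1-s)$, and to
Prasad \cite{Prasad} for $sp>p-1$ and rough kernels. Giovagnoli, Jesus and Silvestre proved
$C^{1,\alpha}$-regularity of fractional $p$-harmonic functions for $2\le p<2/(1-s)$ in
\cite{GJS1}. They extended it to the parabolic equation with $2<p<2/(1-s)$ and tails continuous
in time in \cite{GJS2}. For $1<p<2$, Zhang \cite{Zhang} proved $C^{1,\alpha}$-regularity of
globally bounded fractional $p$-harmonic functions under the restriction $sp>p-1$. We know of no
result on the continuity of the gradient for the singular parabolic equation, or for the
singular elliptic equation with $sp\le p-1$.

Here we treat the whole range $1<p<2/(1-s)$ by a single argument, for general nonlinearities
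and under the minimal tail condition.

\subsection{Main results}
Let $\Omega\subset\R^N$, $N\ge1$, be open and $\Omega_T:=\Omega\times(0,T]$. We study
\begin{equation}\label{PDE}
\partial_tu(x,t)+\mathrm{p.v.}\int_{\R^N}\Phi\Big(\frac{u(x,t)-u(y,t)}{|x-y|^s}\Big)
\frac{\dd y}{|x-y|^{N+s}}=0\quad\text{in }\Omega_T,
\end{equation}
where $\Phi\colon\R\to\R$ is odd and, for some $\Lambda\ge1$ and all $a\ne b$,
\begin{equation}\label{Phi}
\Lambda^{-1}(|a|+|b|)^{p-2}\le\frac{\Phi(a)-\Phi(b)}{a-b}\le\Lambda(|a|+|b|)^{p-2}.
\end{equation}
For $p=2$ this is the class considered in \cite{BLS,DKLN}. The choice $\Phi(a)=|a|^{p-2}a$ gives
the fractional $p$-Laplacian.

\begin{theorem}\label{Thm}
Let $s\in(0,1)$ and $1<p<2/(1-s)$. Let $u$ be a locally bounded, local weak solution to
\eqref{PDE}--\eqref{Phi} in the sense of Definition~\ref{Def}. Then the spatial gradient $Du$
exists and is continuous in $\Omega_T$.

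Moreover, there are $C>1$ and $\beta\in(0,1)$ depending only on $\{N,s,p,\Lambda\}$ with the
following property. Let $M,R>0$ and $S:=M^{2-p}R^{sp}$, and suppose that
$Q:=B_R(x_o)\times(t_o-S,t_o]\Subset\Omega_T$ and
\begin{equation}\label{M}
\|u\|_{L^\infty(Q)}+\int_{t_o-S}^{t_o}\T(t)\dd t\le M,\qquad
\T(t):=\int_{\R^N}\frac{|u(x,t)|^{p-1}}{(R+|x-x_o|)^{N+sp}}\dd x .
\end{equation}
Then $|Du|\le CM/R$ in $Q':=B_{R/2}(x_o)\times(t_o-\frac12S,t_o]$, and
\begin{equation}\label{modulus}
|Du(x_1,t_1)-Du(x_2,t_2)|\le\frac CR\bigg[M\varrho^\beta
+\int_{t_1-\frac12\varrho^{\sigma/2}S}^{t_1}\T(t)\dd t\bigg]
\end{equation}
whenever $(x_i,t_i)\in Q'$, $\varrho\in(0,1]$, $|x_1-x_2|\le\varrho R$ and
$0\le t_1-t_2\le\varrho^\sigma S$.
\end{theorem}

Condition \eqref{M} can be met at every point. It suffices to let $M$ be a large multiple of
one plus a local bound for $|u|$, and then to take $R$ small.

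\begin{corollary}\label{Cor}
Under the assumptions of Theorem~\ref{Thm}, if $\T\in L^{1+\eps}(t_o-S,t_o)$ for some $\eps>0$,
then $Du$ is H\"older continuous in $Q'$. If $u$ does not depend on time and
$B_R(x_o)\Subset\Omega$, then
\[
\|Du\|_{L^\infty(B_{R/2}(x_o))}+R^\beta[Du]_{C^{0,\beta}(B_{R/2}(x_o))}
\le\frac CR\Big[\|u\|_{L^\infty(B_R(x_o))}+(R^{sp}\T)^{\frac1{p-1}}\Big].
\]
\end{corollary}

Stationary solutions are locally bounded, see \cite{DKP}. Hence fractional $p$-harmonic
functions are locally $C^{1,\beta}$ for \emph{all} $1<p<2$ and $s\in(0,1)$. This removes both the
condition $sp>p-1$ and the global boundedness from \cite{Zhang}.

The upper bound on $p$ in Theorem~\ref{Thm} cannot be raised.

\begin{proposition}\label{Sharp}
If $p>2/(1-s)$, then $\partial_tu+(-\Delta_p)^su=0$ has a bounded weak solution in
$\R^N\times(0,\infty)$ such that $u(\cdot,t)$ is not differentiable at the origin for all small
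$t>0$.
\end{proposition}

\begin{remark}
For $p=2$ we have $\sigma=2s$ and $S=R^{2s}$. In this case solutions are locally bounded, and
$\|u\|_{L^\infty(Q)}$ is controlled by the integral of the tail over a larger cylinder
\cite{KW,Liao-Har}. Thus, up to a covering argument, the case $p=2$ of Theorem~\ref{Thm} is
\cite[Theorem~1.1]{BLS}. For $p>2$, Corollary~\ref{Cor} contains the H\"older continuity of the
gradient from \cite{GJS1,GJS2}. None of these results is used in our proof.
\end{remark}

\begin{remark}
We do not settle the endpoint $p=2/(1-s)$. The exponent $\beta$ is not explicit, and we do not
claim that the constants are stable as $s\to1$.
\end{remark}

\subsection{The strategy}
We never differentiate the equation. Instead we prove bounds for differences with step $r$, and
pass from the step $2r$ to the step $r$. An increment of length $2r$ is the sum of two increments
of length $r$. So if the increment of length $r$ at some point exceeds half the bound for $2r$,
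then it falls short of that value on a fixed portion of a ball of radius comparable to $r$. The
nonlocal operator turns this into an absorption term of order $r^{-\sigma}$, and the resulting
losses are summable over dyadic $r$. This is a discrete counterpart, for weak solutions, of the
Ishii--Lions arguments in \cite{BT,JSU,Prasad}. The absorption comes from the mixed term of the
nonlocal energy, whose use goes back to \cite{CCV}. The tail is compensated by time-dependent
levels, as in \cite{KW,Liao-mod,BLS}.

The main obstacle for $p<2$ is that the linearized kernel has no upper bound, so cutoff functions
produce errors that are too large. We therefore localize by varying the \emph{step}, and compare
$u(x+r\zeta(x)e,t)$ with $u(x,t)$. The errors then involve only the dependence of the kernel on
$x-y$, which is regular for every $p$. Localized deformations are a classical device, see
\cite{Caf,Savare}, and they appear for the fractional $p$-Laplacian, with a different aim, in
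\cite{Ortega}.

The preliminary H\"older estimate follows the finite-difference iterations of
\cite{BLSch,BLStr,BDLMS}. The final alternative between a degenerate and a nondegenerate regime
is that of DiBenedetto and Friedman \cite{DF}, brought to the nonlocal setting in
\cite{GJS1,GJS2}.

\section{Notation and definitions}

We write $\data:=\{N,s,p,\Lambda\}$. Unless stated otherwise, $c$ and $C$ are positive constants
depending only on the $\data$. Until Section~\ref{S:sharp} we assume $\sigma>0$ and set
\[
\theta:=\min\{1,p-1\},\qquad\nu:=\min\{\sigma,sp\}=\sigma+\theta-1,\qquad
\gamma:=\min\Big\{1-s,\frac{\nu}{p+7}\Big\}.
\]
Note that $\sigma<2$ and $\gamma<\frac14$. We let $U_\rho:=B_\rho\times(-\rho,0]$ and
$\bt_hv(x,t):=v(x+h,t)-v(x,t)$. For a pair of points $x,y$ we abbreviate
\[
z:=x-y,\qquad\delta v:=v(x,t)-v(y,t),\qquad\xi:=\delta u .
\]
The variable $t$ is often omitted. Suprema and oscillations of $Du$ are understood in the
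essential sense. Finally,
\[
\K(\xi,z):=\Phi\big(\xi/|z|^s\big)|z|^{-N-s}.
\]

\begin{definition}\label{Def}
A function $u\in C((0,T];L^2_{\rm loc}(\Omega))\cap L^p_{\rm loc}((0,T];W^{s,p}_{\rm loc}(\Omega))$
is a local weak solution to \eqref{PDE} if
\[
t\mapsto\int_{\R^N}\frac{|u(x,t)|^{p-1}}{(1+|x|)^{N+sp}}\dd x\quad\text{belongs to }L^1_{\rm loc}((0,T])
\]
and, for all $\phi\in C_c^\infty(\Omega\times(0,T))$,
\[
-\iint u\,\partial_t\phi\dd x\dd t+\frac12\iiint\K(\xi,z)\,\delta\phi\dd x\dd y\dd t=0 .
\]
\end{definition}

The factor $\frac12$, which is absent in \cite{BLS}, can be absorbed into $\Phi$. Below we test
with bounded Lipschitz functions of finite differences of $u$. As usual, this is justified by a
mollification in time, cf.\ \cite[Appendix~B]{Liao-Hol}.

\section{Preliminaries}

\subsection{The kernel}
Put $H(\xi,a):=(|\xi|+|a|)^{p-2}|a|$, with $H(\xi,0):=0$. This function is nondecreasing in $|a|$
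and satisfies $H(\xi,2a)\le CH(\xi,a)$. Moreover, $H(\xi,a)\ge|a|^{p-1}$ if $p\ge2$, and
$H(\xi,a)\le|a|^{p-1}$ if $p\le2$. For $R>0$ let
\[
\K_R(\xi,z):=\min\{1,(2-2|z|/R)_+\}\,\K(\xi,z).
\]
Let $\K_*$ be any of $\K_R$, $\K-\K_R$ and $\K_R-\K_{R'}$ with $R'\le R$. Then $\K_*$ is odd and
nondecreasing in $\xi$ and even in $z$. By \eqref{Phi},
\begin{equation}\label{Kup}
|\K_*(\xi+a,z)-\K_*(\xi,z)|\le\frac{CH(\xi,a)}{|z|^{N+sp}},\qquad
|D_z\K_*(\xi,z)|\le\frac{C|\xi|^{p-1}}{|z|^{N+sp+1}},
\end{equation}
and
\begin{equation}\label{Klow}
|\K_R(\xi+a,z)-\K_R(\xi,z)|\ge\frac{cH(\xi,a)}{|z|^{N+sp}}\qquad\text{if }|z|\le\tfrac12R .
\end{equation}

\subsection{Equations of finite range and scaling}
We say that $u$ \emph{solves $(E_R)$ in $B_\rho\times I$ with source
$f\in L^1(I;L^\infty(B_\rho))$} if the following holds. In $B_{\rho+R}\times I$ the function $u$ is
bounded and has the local regularity of Definition~\ref{Def}, and
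\[
-\iint u\,\partial_t\phi\dd x\dd t+\frac12\iiint\K_R(\xi,z)\,\delta\phi\dd x\dd y\dd t
=\iint f\phi\dd x\dd t
\]
for all test functions $\phi$ in $B_\rho\times I$.

Given a point $(x_1,t_1)$ and $\rho,\lambda>0$, define
\begin{equation}\label{scaling}
u_{\rho,\lambda}(x,t):=\frac1{\lambda\rho}\,u\big(x_1+\rho x,\,t_1+\lambda^{2-p}\rho^\sigma t\big).
\end{equation}
This replaces $\Phi$ by $a\mapsto\mu^{1-p}\Phi(\mu a)$ with $\mu=\lambda\rho^{1-s}$, which again
satisfies \eqref{Phi}. The range $R$ becomes $R/\rho$, and the source is multiplied by
$\lambda^{1-p}\rho^{\sigma-1}$. Hence a bound $|\delta f|\le g(t)|z|+\eps|z|^\theta$ turns into a bound
of the same form, in which
\begin{equation}\label{scalef}
\int g\dd t\ \text{ is divided by }\lambda,\qquad\eps\ \text{ is multiplied by }\lambda^{1-p}\rho^\nu .
\end{equation}

Using \eqref{scaling} with $\rho=R$ and $\lambda=M/R$, it suffices to prove Theorem~\ref{Thm} for
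$M=R=1$ and $(x_o,t_o)=(0,0)$. We call such solutions \emph{normalized}. They satisfy $|u|\le1$ in
$U_1$ and $\int_{-1}^0\T\dd t\le1$.

\begin{lemma}\label{L:loc}
Let $u$ be normalized and $\ell\in(0,1)$. Then $u$ solves $(E_\ell)$ in $U_{1-\ell}$ with a source
satisfying $|f|\le C(1+\T)$ and
\[
f(x',t)-f(x,t)\le C(1+\T(t))\big(|x-x'|+d\big)+Cd^\theta,\qquad d:=(u(x,t)-u(x',t))_+,
\]
where $C=C(\data,\ell)$.
\end{lemma}

\begin{proof}
Let $\K_*=\K-\K_\ell$, which vanishes for $|z|\le\ell/2$. The source is
\[
f(x,t)=-\int_{\R^N}\K_*\big(u(x,t)-u(y,t),x-y\big)\dd y,
\]
and the bound for $|f|$ follows from \eqref{Kup}. Replacing $x$ by $x'$ in the second argument of
$\K_*$ changes the integral by at most $C(1+\T)|x-x'|$. Replacing $u(x)$ by $u(x')$ in the first
argument does not increase $f$ if $d=0$, by monotonicity. If $d>0$, it increases $f$ by at most
$C\int H(\xi,d)(1+|y|)^{-N-sp}\dd y$. This is bounded by $Cd^{p-1}$ if $p<2$, and by $C(1+\T)d$ if
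$p\ge2$.
\end{proof}

\section{Energy inequalities}

The first inequality will give H\"older continuity with any exponent below one. For $n\ge p$ and
$\alpha\in(0,1)$ we say that $(P_{\alpha,n})$ holds if, for every $\rho\in(0,1)$, all normalized
solutions satisfy
\[
\|\bt_hu\|_{L^n(U_\rho)}\le C(\data,\alpha,n,\rho)\,|h|^\alpha\qquad\text{for }|h|\le\tfrac12(1-\rho).
\]

\begin{lemma}\label{L:energy}
Assume $(P_{\alpha,n})$ with $\alpha\ge s$, and put $q:=n-p+1$ and $n_*:=\min\{n,q+1\}$. Let $u$ be
normalized, $\rho\in(0,1)$, $\ell:=\frac1{10}(1-\rho)$ and $|h|\le\frac12\ell$. Then $w:=\bt_hu$ and
$V:=|\xi|+|\delta w|$ satisfy
\[
\sup_{-\rho<t\le0}\int_{B_\rho}|w|^{q+1}\dd x
+\iint_{U_{\rho+\ell}}\int_{B_{\ell/2}(x)}\frac{V^{p-2}|\delta w|^{q+1}}{|z|^{N+sp}}\dd y\dd x\dd t
\le C|h|^{\alpha n_*}
\]
with $C=C(\data,\alpha,n,\rho)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a Lipschitz cutoff function with $\zeta=1$ in $U_{\rho+\ell}$ and $\zeta=0$ outside
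$U_{\rho+2\ell}$. Subtract $(E_\ell)$ from its translate and test with $\phi=\zeta^2|w|^{q-1}w$. The
diffusion term has the symmetric integrand $\D\,\delta\phi$, where
$\D:=\K_\ell(\xi+\delta w,z)-\K_\ell(\xi,z)$ has the sign of $\delta w$.

By symmetry let $\zeta(x)\ge\zeta(y)$, and put $\bar w:=|w(x)|+|w(y)|$. Then
\[
\delta\phi=\zeta^2(x)\,\delta(|w|^{q-1}w)+|w(y)|^{q-1}w(y)\,\delta(\zeta^2).
\]
The first term has the sign of $\delta w$, and its size is comparable to
$\zeta^2(x)\bar w^{q-1}|\delta w|$. The second is at most $C\zeta(x)\bar w^q|z|$ in size. Hence, if
$\zeta(x)|\delta w|\ge C_o\bar w|z|$ for a large constant $C_o$, then
$\D\,\delta\phi\ge c\zeta^2(x)|\D||\delta w|^q$. In the opposite case both sides of this inequality are
bounded in size by $C\zeta(x)H(\xi,\delta w)\bar w^q|z|^{1-N-sp}$. Therefore
\[
\D\,\delta\phi\ge c\zeta^2(x)|\D||\delta w|^q-\frac{C\mathcal E}{|z|^{N+sp}},\qquad
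\mathcal E:=\begin{cases}V^{p-2}\bar w^{q+1}|z|^2,&p\ge2,\\ \bar w^n|z|^p,&p<2.\end{cases}
\]
Only pairs $x,y\in B_{\rho+3\ell}$ with $|z|\le\ell$ contribute. For fixed $z$, property $(P_{\alpha,n})$
bounds the $L^n$-norms of $V$ and $\bar w$ in $(x,t)$ by $C|z|^\alpha$ and $C|h|^\alpha$. If $p\ge2$,
we use H\"older's inequality and $\alpha(p-2)+2-sp\ge2-2s>0$. If $p<2$, we use $p>sp$. In both cases
the error term integrates to at most $C|h|^{\alpha n_*}$.

The term with $\partial_t\zeta^2$ obeys the same bound, by H\"older's inequality if $p\ge2$ and by
$|w|\le2$ if $p<2$. Finally, Lemma~\ref{L:loc} gives $\phi\,\bt_hf\le C(1+\T)|h|\,\zeta^2|w|^q$ for
either sign of $w$. By Young's inequality, the integral of this term is at most a small multiple of
$\sup_t\int\zeta^2|w|^{q+1}\dd x$ plus $C|h|^{q+1}$. We absorb the former and conclude by \eqref{Klow}.
\end{proof}

The second inequality leads to an approximate comparison principle, on which the rest of the paper
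is based. Let $0<r\le\frac12$, $1\le L\le1/r$, $R\ge8L$, $0<\Theta\le\frac14$ and $t_1\in[-2,0)$. Let
$u$ solve $(E_R)$ in $B_R\times[t_1,0]$ with source $f$. Given a unit vector $e$, functions
$\varphi,\psi$ on $\R^N$, and an absolutely continuous function $k$, put
\[
\Psi(x):=x+(r+\varphi(x))e,\qquad w(x,t):=u(\Psi(x),t)-u(x,t)-\psi(x)-k(t)
\]
in $B_{2R-1}\times[t_1,0]$. We consider two situations.
\begin{itemize}
\item[(A)] $L=1$, $\varphi=0$, $|\delta\psi|\le\Theta\min\{1,|z|\}$, and
$|\xi|\le\max\{|z|^{1-\gamma},|z|\}$ for $x,y\in B_{2R}$. Here we set $\E:=\Theta^\theta$.
\item[(B)] $\psi=0$, $\varphi\in C_c^2(B_L)$, $|\varphi|+L|D\varphi|+L^2|D^2\varphi|\le\Theta$, and
$|Du|\le1$ in $B_{2R}$. Here we set $\E:=\Theta L^{-\sigma}$.
\end{itemize}
At points where $w(x,t)>0$ we define the absorption term
\[
\G(x,t):=\int_{B_{4L}(x)\cap\{w(\cdot,t)\le0\}}\frac{H(\xi,\delta w)}{|z|^{N+sp}}\dd y .
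\]

\begin{lemma}\label{L:comp}
There exist $c_1,C_1,r_*>0$ depending only on the $\data$ such that the following holds in either
situation. Suppose that $r\le r_*$ and that, for some $a,\Gamma>0$,
\begin{itemize}
\item[(i)] $w(x,t)\le0$ if $|x|\ge L$ or $t=t_1$;
\item[(ii)] $c_1\G+k'-(f\circ\Psi-f)\ge\Gamma+C_1\E$ a.e.\ in $\{w>0\}$;
\item[(iii)] $\Theta\E\le r^\gamma a\Gamma$ and $\Gamma\le a/r^2$;
\item[(iv)] $|\delta w|\le\frac12a$ whenever $|z|\le r^{N+2p+3}$.
\end{itemize}
Then $w\le a$.
\end{lemma}

\begin{proof}
Let $q\ge2$, $W:=w_+$ and $\phi:=W^q$. The map $\Psi$ is a $C^2$-diffeomorphism of $\R^N$ with Jacobian
$J=1+\partial_e\varphi$. Write $\tilde z:=\Psi(x)-\Psi(y)$ and $\tilde\xi:=u(\Psi(x))-u(\Psi(y))$. Test
$(E_R)$ with $(\phi/J)\circ\Psi^{-1}$, change variables, and subtract $(E_R)$ tested with $\phi$. This
gives
\begin{equation}\label{identity}
\frac1{q+1}\frac{\mathrm d}{\mathrm dt}\int W^{q+1}\dd x+\frac12\iint\mathcal I\dd x\dd y
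=\int(f\circ\Psi-f-k')\phi\dd x,
\end{equation}
with the symmetric integrand
\begin{align*}
\mathcal I&=\K_R(\tilde\xi,\tilde z)\big(J(y)\phi(x)-J(x)\phi(y)\big)-\K_R(\xi,z)\,\delta\phi\\
&=(\D+\D')\,\delta\phi-\K_R(\tilde\xi,\tilde z)\,\phi(y)\,\delta J ,
\end{align*}
where
\[
\D:=\K_R(\tilde\xi,z)-\K_R(\xi,z),\qquad\D':=J(y)\K_R(\tilde\xi,\tilde z)-\K_R(\tilde\xi,z).
\]
By symmetry it suffices to consider $w(x)\ge w(y)$ and $w(x)>0$. Then $x\in B_L$ and
\[
0\le\delta\phi\le\min\{\phi(x),\,qW^{q-1}(x)\,\delta w\}.
\]
We claim that for such pairs
\begin{equation}\label{claim}
\mathcal I\ge c_1\chi_{\{|z|\le4L\}}\frac{H(\xi,\delta w)}{|z|^{N+sp}}\,\delta\phi-\mathcal R,\qquad
\int\mathcal R\dd y\le C_1\E\phi(x)+Cq\,\Theta\E\,W^{q-1}(x),
\end{equation}
with some $\mathcal R\ge0$.

\emph{Situation} (A). Here $\mathcal I=\D\,\delta\phi$ and $\tilde\xi-\xi=\delta w+\delta\psi$. If
$\delta w\ge2|\delta\psi|$, then monotonicity and \eqref{Klow} allow $\mathcal R=0$. Otherwise
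$|\D||z|^{N+sp}+H(\xi,\delta w)\le CH(\xi,\delta\psi)$, and we may take
\[
\mathcal R=Cq\,W^{q-1}(x)H(\xi,\delta\psi)|\delta\psi|\,|z|^{-N-sp}.
\]
If $p<2$, then $H(\xi,\delta\psi)|\delta\psi|\le\Theta^p\min\{1,|z|\}^p$. If $p\ge2$, the same quantity is
at most $C\Theta^2\max\{|z|^s,|z|\}^{p-2}\min\{1,|z|\}^2$, because $1-\gamma\ge s$. Since $s<1$ and
$\sigma>0$, both bounds are integrable against $|z|^{-N-sp}$. The integral is at most
$C\Theta^{1+\theta}=C\Theta\E$.

\emph{Situation} (B). Now $\tilde\xi-\xi=\delta w\ge0$, so $\D\ge0$. The quantity $V:=|\xi|+\delta w$
satisfies $|\tilde\xi|\le V\le4|z|$. We have $|\tilde z-z|\le\min\{\Theta|z|/L,2\Theta\}$ and
$|J(y)-1|\le\Theta/L$. Moreover, $J(y)=1$ unless $y\in B_L$, in which case $|z|\le2L$. Thus \eqref{Kup}
yields
\[
|\D'|\le\frac{C\Theta}{L+|z|}\,\frac{|\tilde\xi|^{p-1}}{|z|^{N+sp}} .
\]
The last term of $\mathcal I$ vanishes unless $y\in B_L$, and it is at most
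$C\Theta L^{-2}|z|^{p-N-sp}\phi(x)$ in size. For $|z|>4L$ we have
$|\D'\delta\phi|\le C\Theta|z|^{-N-\sigma}\phi(x)$. Both contributions integrate to at most
$C\Theta L^{-\sigma}\phi(x)=C\E\phi(x)$.

For $|z|\le4L$, \eqref{Klow} gives
\[
\D\ge c\,\frac{H(\xi,\delta w)}{|z|^{N+sp}},\qquad
H(\xi,\delta w)=V^{p-1}\frac{\delta w}V\ge|\tilde\xi|^{p-1}\frac{\delta w}{4|z|}.
\]
Hence $|\D'|\le\frac12\D$ if $\delta w\ge C_o\Theta|z|/L$ with $C_o$ large. Otherwise
\[
|\D'\delta\phi|\le Cq\,\Theta^2L^{-2}|z|^{p-N-sp}W^{q-1}(x),
\]
and the integral of this over $|z|\le4L$ is $Cq\,\Theta\E W^{q-1}(x)$. This proves \eqref{claim}.

Note that $\delta\phi=\phi(x)$ if $w(y)\le0$. So \eqref{identity}, \eqref{claim} and (ii) imply
\[
\frac1{q+1}\frac{\mathrm d}{\mathrm dt}\int W^{q+1}\dd x+\Gamma\int W^q\dd x
\le Cq\,\Theta\E\int_{B_L}W^{q-1}\dd x .
\]
By Young's inequality, (i) and (iii),
\[
\sup_t\int W^{q+1}\dd x\le C(q)L^N\Gamma\Big(\frac{\Theta\E}\Gamma\Big)^q
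\le C(q)\,r^{\gamma q-N-2}a^{q+1}.
\]
If $w>a$ at some point, then by (iv) the left-hand side is at least $c(q)\,r^{N(N+2p+3)}a^{q+1}$. Fix
$q$ by $\gamma q=N(N+2p+3)+N+3$. Then we reach a contradiction for $r\le r_*(\data)$.
\end{proof}

\section{Lipschitz regularity}

\subsection{Almost Lipschitz regularity}

\begin{proposition}\label{P:holder}
Normalized solutions satisfy $|\delta u|\le C(\data)|z|^{1-\gamma}$ in $U_{7/8}$.
\end{proposition}

\begin{proof}
We use the identity
\begin{equation}\label{split}
\bt_hv(x)=\bt_\zeta v(x)+\bt_{h-\zeta}v(x+\zeta),
\end{equation}
averaged over $\zeta\in B_{|h|/2}(h/2)$. It bounds the $L^n$-norm of $\bt_hv$ by the $L^n$-mean of
$\bt_\zeta v$ over $\zeta\in B_{|h|}$, taken on a slightly larger ball.

Test $(E_\ell)$ with $u$ times the $p$-th power of a cutoff function. Since $|u|\le1$ and
$|f|\le C(1+\T)$, the usual Caccioppoli inequality bounds the $L^p_tW^{s,p}_x$-norm of $u$ on each
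$U_\rho$. By \eqref{split}, $(P_{s,p})$ holds.

Assume now $(P_{\alpha,n})$ with $\alpha\ge s$, and use the notation of Lemma~\ref{L:energy}. Restricting
its double integral to $|z|\le|h|$ gives
\[
\fint_{B_{|h|}}\iint_{U_{\rho+\ell}}V^{p-2}|\delta w|^{q+1}\dd x\dd t\dd z\le C|h|^{\alpha n_*+sp}.
\]
If $p\ge2$, the integrand dominates $|\delta w|^n$, and $\alpha n_*+sp\ge\alpha n+\sigma$. If $p<2$, then
$n_*=n$, and we distinguish whether or not $|\delta w|\ge\eps V$. This gives
\[
|\delta w|^n\le\eps^{p-2}V^{p-2}|\delta w|^{q+1}+\eps^nV^n .
\]
We take $\eps=|h|^{sp/2}$ and recall that the $L^n$-norm of $V$ is at most $C|h|^\alpha$. In both cases
\[
\fint_{B_{|h|}}\iint_{U_{\rho+\ell}}|\delta w|^n\dd x\dd t\dd z\le C|h|^{\alpha n+\nu/2}.
\]
By \eqref{split}, $\|\bt_h\bt_hu\|_{L^n(U_\rho)}\le C|h|^{\alpha+\nu/(2n)}$ for $|h|\le\ell/2$. We iterate
$\bt_hu=\frac12\bt_{2h}u-\frac12\bt_h\bt_hu$ until the step exceeds $\ell/2$, where we use $|u|\le1$. This
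yields $(P_{\alpha',n})$ for every $\alpha'<\min\{1,\alpha+\nu/(2n)\}$.

After finitely many steps, $(P_{s,n})$ thus implies $(P_{\alpha,n})$ for all $\alpha<1$. Since $|u|\le1$,
the latter implies $(P_{s,n'})$ for $n\le n'<n/s$. Consequently $(P_{\alpha,n})$ holds for all $n\ge p$ and
$\alpha<1$. The first term in Lemma~\ref{L:energy} and Campanato's theorem now show that $u(\cdot,t)$ is
H\"older continuous with exponent $(\alpha n_*-N)/(q+1)$, uniformly in $t$. This exponent exceeds
$1-\gamma$ if $\alpha$ is close to $1$ and $n$ is large.
\end{proof}

As $u$ is also continuous in time with values in $L^2_{\rm loc}$, it is continuous. In particular, bounds
for $Du$ that hold a.e.\ in a cylinder hold a.e.\ on each of its time slices.

\subsection{$W^{1,\infty}$-regularity}
The next result bounds a directional derivative by one difference quotient. The level $m$ may be
negative, which will matter in Section~\ref{S:cont}.

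\begin{proposition}\label{P:descent}
There exist $\bar r,C_2>0$ depending only on the $\data$ with the following property. Let $R\ge8$, and let
$u$ solve $(E_R)$ in $B_R\times[-1,0]$, with $|\xi|\le\max\{|z|^{1-\gamma},|z|\}$ in $B_{2R}$. Let $e$ be a
unit vector, $m\ge-1$ and $0\le g\in L^1(-1,0)$. Suppose that for all $r\in(0,1)$,
\[
\bt_{re}f\le g(t)r+r^\theta\qquad\text{a.e.\ in }\{\bt_{re}u\ge mr\}\cap(B_1\times[-1,0]).
\]
If $\bt_{r_0e}u\le mr_0$ in $B_1\times[-1,0]$ for some $r_0\in(0,\bar r]$, then
\[
\partial_eu\le m+\int_{-1}^0g\dd t+C_2r_0^\gamma\qquad\text{in }B_{1/2}\times[-\tfrac12,0]
\]
in the sense of distributions.
\end{proposition}

\begin{proof}
Let $b(x):=\min\{1,(2|x|-1)_+\}$, $\vartheta(t):=(-2t-1)_+$ and $G(t):=\int_{-1}^tg$. For
$r_j:=2^{-j}r_0$ put
\[
v_j:=\bt_{r_je}u-2r_j^{1-\gamma}(b+\vartheta)-r_j(m+G),\qquad\kappa_j:=3\sum_{i=1}^jr_i^\gamma .
\]
Since $m\ge-1$, we have $v_j\le0$ if $|x|\ge1$ or $t=-1$. We prove by induction that $v_j\le r_j\kappa_j$.
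Dividing by $r_j$ and letting $j\to\infty$ then gives the assertion. The case $j=0$ holds by hypothesis.

Let $j\ge1$, $r:=r_j$, $a:=r^{1+\gamma}$ and $w:=v_j-r\kappa_{j-1}-2a$. As $(2r)^{1-\gamma}\le2r^{1-\gamma}$
and $|Db|\le2$,
\[
v_j(y)+v_j(y+re)\le v_{j-1}(y)+4r^{2-\gamma}\le2r\kappa_{j-1}+2a\qquad\text{for }y\in B_2 .
\]
Hence $w(y)+w(y+re)\le-2a$. For $x\in B_1$, the set $\{w\le-a\}\cap B_{2r}(x)$ therefore has measure at least
$\frac12|B_r|$. If $w(x)>0$, then on this set
\[
H(\xi,\delta w)\ge H(\xi,a)\ge c\,r^{p-1+(p+1)\gamma}.
\]
Here we used $H(\xi,a)\ge a^{p-1}$ if $p\ge2$, and $|\xi|+a\le Cr^{1-\gamma}$ if $p<2$. It follows that
\[
\G\ge c\,r^{1-\sigma+(p+1)\gamma}=c\,r^{-\gamma}\Gamma,\qquad\Gamma:=r^{1-\sigma+(p+2)\gamma}.
\]
We are in situation (A), with $\psi=2r^{1-\gamma}b$ and $\Theta=4r^{1-\gamma}$. On $\{w>0\}$ we have
$\bt_{re}u\ge mr$, and so
\[
k'-\bt_{re}f\ge-4r^{1-\gamma}-r^\theta\ge-5r^{\theta-\gamma}.
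\]
Moreover $\E\le4r^{\theta-\gamma}$, and $r^{\theta-\gamma}\le r^{4\gamma}\Gamma$ because
$\theta=1-\sigma+\nu$ and $\nu\ge(p+7)\gamma$. This gives (ii) of Lemma~\ref{L:comp} for small $\bar r$. It
also gives $\Theta\E\le16r^{2\gamma}a\Gamma$, and (iii) follows. Condition (iv) holds since
$|\delta w|\le C|z|^{1-\gamma}$ for $|z|\le1$. Thus $w\le a$, which means $v_j\le r\kappa_j$.
\end{proof}

\begin{proposition}\label{P:lip}
Normalized solutions satisfy $|Du|\le\lambda_0$ in $U_{3/4}$, for some $\lambda_0=\lambda_0(\data)\ge1$.
\end{proposition}

\begin{proof}
Apply \eqref{scaling} at a point of $U_{3/4}$ with $\lambda=C\rho^{-\gamma}$, where $C$ is the constant of
Proposition~\ref{P:holder}. Since $\gamma<\sigma$, we can fix $\rho=\rho(\data)$ so that $16\rho<\frac18$ and
$\lambda^{2-p}\rho^\sigma<\frac18$. Then $|\delta u_{\rho,\lambda}|\le|z|^{1-\gamma}$ in
$B_{16}\times[-1,0]$. By Lemma~\ref{L:loc} with $\ell=8\rho$, the function $u_{\rho,\lambda}$ solves $(E_8)$.
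Its source satisfies $\bt_hf\le g(t)|h|$ wherever $\bt_hu_{\rho,\lambda}\ge0$, with $\int g\le C$. So
Proposition~\ref{P:descent} applies in every direction, with $r_0=\bar r$ and $m=\bar r^{-\gamma}$.
\end{proof}

\section{Expansion of positivity}

Let $c_o:=1/(2\sqrt N)$ and $\omega\in(0,1]$. We say that $u$ satisfies $(G_\omega)$ in a cylinder if
$|Du|\le1$ there and if, in the case $\omega<1$, there is an orthonormal basis $e_1,\dots,e_N$ with
\[
\partial_{e_i}u\ge c_o,\qquad\osc\partial_{e_i}u\le\omega\qquad(i=1,\dots,N).
\]
Thus $\omega=1$ is the possibly degenerate regime, and $\omega<1$ is the nondegenerate one. In both,
$\osc Du\le C\omega$.

We write $u\in\mathcal S(R,\omega,\eps,g)$, where $0\le g\in L^1(-2,0)$, if $u$ solves $(E_R)$ in
$B_R\times[-2,0]$, satisfies $(G_\omega)$ in $B_{2R}\times[-2,0]$, and has a source with
\[
|\delta f|\le g(t)|z|+\eps\omega|z|^\theta\qquad\text{for }x,y\in B_R,\ |z|\le1 .
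\]
For such $u$ we call $(e,m)$ an \emph{admissible pair} in the following two cases:
\begin{itemize}
\item $\omega=1$, $e$ is any unit vector, and $m=1$;
\item $\omega<1$, $e=\pm e_i$, and $m=\sup_{B_{2R}\times[-2,0]}\partial_eu$.
\end{itemize}
Then $c_o\le|m|\le1$ and $0\le m-\partial_eu\le2\omega$. Fix $\phi_o\in C_c^\infty(B_3;[0,1])$ with
$\phi_o=1$ in $B_2$, and set
\[
\mathfrak m_e(t):=\int\phi_o\,(m-\partial_eu(\cdot,t))\dd x .
\]
The aim of this section is to spread the positivity of $m-\partial_eu$ from one time slice to a full
cylinder.

\begin{proposition}\label{P:exp}
For $\mu\in(0,1)$ there exist $\eps,\eta,t_*\in(0,\frac14]$ and $R_o\ge8$, depending only on the $\data$ and
$\mu$, such that the following holds. Let $R\ge R_o$ and $u\in\mathcal S(R,\omega,\eps,g)$ with
$\int_{-2}^0g\le\eps\omega$, and let $(e,m)$ be admissible. If $\mathfrak m_e(t_o)\ge\mu\omega$ for some
$t_o\in[-1,0]$, then
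\[
m-\partial_eu\ge\eta\omega\qquad\text{a.e.\ in }B_1\times[-t_*,0].
\]
\end{proposition}

\subsection{Preparatory tools}
Suppose that $(G_\omega)$ holds in $B_\rho(x)$, and that $p\ge2$ or $\omega<1$. Then
\begin{equation}\label{Schur}
\int_{B_\rho(x)}H(\xi,a)\dd y\le C\rho^{N+p-2}a\qquad\text{for }0\le a\le2\rho .
\end{equation}
For $p\ge2$ this follows from $|\xi|\le\rho$. For $p<2$ we use $H(\xi,a)\le|\xi|^{p-2}a$. Since
$\partial_{e_1}u\ge c_o$, the integral of $|\xi|^{p-2}$ along any chord parallel to $e_1$ is at most
$c_o^{-1}\int_{-\rho}^\rho|\xi|^{p-2}\dd\xi=C\rho^{p-1}$.

The first lemma shortens the range of the equation.

\begin{lemma}\label{L:range}
Let $1\le R'\le R$. Suppose that $u$ solves $(E_R)$ in $B_R\times I$ with source $f$, and satisfies
$(G_\omega)$ in $B_{2R}\times I$. Then $u$ solves $(E_{R'})$ in $B_R\times I$ with source $f+f_1$, where
\[
|\delta f_1|\le C_3\,\omega\,(R')^{-\nu}|z|^\theta\qquad\text{for }x,y\in B_R,\ |z|\le1,
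\]
and $C_3=C_3(\data)$.
\end{lemma}

\begin{proof}
We have $f_1(x)=-\int(\K_R-\K_{R'})(u(x)-u(x-z),z)\dd z$. Replacing $x$ by $x+h$ changes the first argument by
at most $C\omega|h|$. Thus
\[
|\bt_hf_1(x)|\le C\int_{R'/2\le|z|\le R}\frac{H(\xi,\omega|h|)}{|z|^{N+sp}}\dd z .
\]
If $p<2$ and $\omega=1$, this is at most $C|h|^{p-1}(R')^{-sp}$. In the other cases we apply \eqref{Schur} on
dyadic annuli and get $C\omega|h|(R')^{-\sigma}$. Both bounds imply the claim.
\end{proof}

The second lemma propagates the mass for a short time.

\begin{lemma}\label{L:mass}
Let $u\in\mathcal S(R,\omega,\eps,g)$ with $R\ge8$ and $\eps\le1$, and let $(e,m)$ be admissible. Then
$\mathfrak m_e$ is absolutely continuous and $|\mathfrak m_e'|\le C(\omega+g)$.
\end{lemma}

\begin{proof}
We have $\mathfrak m_e=m\int\phi_o+\int u\,\partial_e\phi_o$. By Lemma~\ref{L:range}, $u$ solves $(E_1)$ with a
source whose oscillation in $B_3$ is at most $C(\omega+g)$. Test this equation with $\partial_e\phi_o$, which has
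mean zero. It remains to show that
\[
\Big|\iint\K_1(\xi,z)\,\delta(\partial_e\phi_o)\dd x\dd y\Big|\le C\omega .
\]
For $\omega=1$ this holds because the integrand is at most $C|z|^{p-N-sp}$ in size. For $\omega<1$ choose
$\mathbf q\in\R^N$ with $|Du-\mathbf q|\le C\omega$. The integral vanishes when $\xi$ is replaced by
$\mathbf q\cdot z$, as one sees by integrating in $x$ for fixed $z$. By \eqref{Kup}, this replacement changes the
integrand by at most $CH(\xi,\omega|z|)|z|^{1-N-sp}$. We conclude by \eqref{Schur} on dyadic annuli, since
$p>sp$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:exp}}
In this proof constants may also depend on $\mu$. By Lemma~\ref{L:mass} there is $t_*\in(0,\frac14]$ such that, if
$\eps\le t_*$,
\begin{equation}\label{massI}
\mathfrak m_e(t)\ge\tfrac12\mu\omega\qquad\text{for }t\in[t_1,t_o],\quad t_1:=t_o-2t_* .
\end{equation}
For a small $r_0$, to be chosen in terms of the $\data$ and $\mu$, set
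\[
L:=1/r_0,\qquad R_o:=8L,\qquad A:=\omega\,r_0^{N+2p+1},\qquad\eps:=r_0^{N+2p+3}.
\]
Take $b\in C_c^2(B_L;[0,1])$ with $b=1$ in $B_1$ and $L|Db|+L^2|D^2b|\le C$. Let
$\zeta:=1+Ab/m$, so that $\frac12\le\zeta\le\frac32$. Let $\vartheta$ be the continuous function on $[t_1,0]$ that
decreases linearly from $1$ to $0$ on $[t_1,t_o-t_*]$ and has slope $\frac18$ afterwards. With
$G(t):=2\int_{t_1}^tg$ and $r_j:=2^{-j}r_0$, define
\[
\Psi_j(x):=x+r_j\zeta(x)e,\qquad v_j:=u\circ\Psi_j-u-r_j(m+A\vartheta+G).
\]
Since $\partial_eu\le m$, we have $u\circ\Psi_j-u\le r_j\zeta m=r_j(m+Ab)$. Therefore $v_j\le0$ if $|x|\ge L$ or
$t=t_1$. We shall prove that
\begin{equation}\label{induction}
v_j\le r_jA\kappa_j,\qquad\kappa_j:=\tfrac18+3\sum_{i=1}^jr_i^\gamma\le\tfrac14 .
\end{equation}

At step $j$ we write $r=r_j$ and $\Psi=\Psi_j$, and we apply Lemma~\ref{L:comp} to $w=v_j-\mathrm{const}$ with a
nonnegative constant. We are in situation (B), condition (i) holds, and
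\begin{equation}\label{common}
\Theta=CAr,\qquad\E=CArL^{-\sigma},\qquad
k'-(f\circ\Psi-f)\ge Ar\vartheta'-2Ar_0^2r^\theta .
\end{equation}
Moreover $|Dw|\le|Du\circ\Psi-Du|+r|D\zeta|\le C\omega$. Hence $|\delta w|\le CAr^2$ for $|z|\le r^{N+2p+3}$, and
(iv) will hold for our choices of $a$.

\smallskip
\emph{The step $j=0$.} Here $r=r_0$ and $w=v_0$. We take $a:=\frac18Ar$ and $\Gamma:=\frac1{16}Ar$. Then
$\Theta\E\le Cr^\sigma a\Gamma$, so (iii) holds. For $t>t_o-t_*$, condition (ii) follows from \eqref{common} alone,
because $\vartheta'=\frac18$ and $\E=CAr^{1+\sigma}$.

Let $t_1<t<t_o-t_*$. The function $d:=m-\bt_{re}u/r$ is an average of translates of $m-\partial_eu$. So
$0\le d\le2\omega$, and $\int_{B_4}d\dd y\ge\frac12\mu\omega$ by \eqref{massI}. Hence $d\ge c\,\omega$ on a set
$\Sigma\subset B_4$ with $|\Sigma|\ge c$. On $\Sigma$,
\[
w\le-rd+rA/c_o\le-c\,\omega r .
\]
Let $w(x,t)>0$. We claim that $H(\xi,\delta w)\ge c\,\omega r^{p+1}$ on at least half of $\Sigma$. There are three
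cases.
\begin{itemize}
\item If $p\le2$, then $|\xi|\le4L$ gives $H(\xi,c\,\omega r)\ge c\,\omega r^{3-p}$.
\item If $p>2$ and $\omega=1$, then $H(\xi,cr)\ge c\,r^{p-1}$.
\item If $p>2$ and $\omega<1$, then $\{y\in B_4:|\xi|\le r\}$ has measure at most $Cr$, since
$\partial_{e_1}u\ge c_o$. Outside this set $H(\xi,c\,\omega r)\ge c\,\omega r^{p-1}$.
\end{itemize}
As $|z|<4/r$ on $\Sigma$, we obtain $\G\ge c\,\omega r^{p+1+N+sp}\ge cA$. The other terms in (ii) are at most $CAr$
in size, so (ii) holds if $r_0$ is small. Lemma~\ref{L:comp} gives \eqref{induction} for $j=0$.

\smallskip
\emph{The step from $j-1$ to $j$.} Let $a:=Ar^{1+\gamma}$ and $w:=v_j-rA\kappa_{j-1}-2a$. Since
$|\Psi\circ\Psi-\Psi_{j-1}|=r|\zeta\circ\Psi-\zeta|\le CAr^2\le2a$, we have
$v_j+v_j\circ\Psi\le v_{j-1}+2a$. By the induction hypothesis,
\begin{equation}\label{halving}
w+w\circ\Psi\le-2a .
\end{equation}
Let $w(x,t)>0$, and let $\bar x$ be the midpoint of $x$ and $\Psi(x)$. Then
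\[
|u(\bar x)-u(x)|\ge\tfrac14c_or,\qquad|u(\Psi(x))-u(\bar x)|\ge\tfrac14c_or .
\]
If $\omega<1$, this holds because $\partial_eu$ has a fixed sign and $|\partial_eu|\ge c_o$. If $\omega=1$, it holds
because $u(\Psi(x))-u(x)>r$, while each half of the segment has length at most $\frac34r$ and $|Du|\le1$.

Put $B':=B_{c_or/8}(\bar x)$. For $y\in B'$ we get $|\xi|\ge\frac18c_or$. For $y\in\Psi^{-1}(B')$ we get
$|u(\Psi(x))-u(\Psi(y))|\ge\frac18c_or$. Thus $cr\le|\xi|+|\delta w|\le Cr$ and $|z|\le Cr$ on
$B'\cup\Psi^{-1}(B')$. By \eqref{halving}, $w\le-a$ on a subset of this union of measure at least $cr^N$.
Consequently
\[
\G\ge c\,a\,r^{p-2-sp}=c\,r^{-\gamma}\Gamma,\qquad\Gamma:=a\,r^{\gamma-\sigma}=Ar^{1+2\gamma-\sigma}.
\]
By \eqref{common}, the unfavorable terms in (ii) other than $\Gamma$ are at most
$CAr^\theta=Cr^{\nu-2\gamma}\Gamma$. Also $\Theta\E\le CA^2r^2=Cr^{\sigma-3\gamma}a\Gamma$. Since
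$\sigma\ge\nu\ge8\gamma$, conditions (ii) and (iii) hold for small $r_0$, independently of $j$. Hence $w\le a$,
which is \eqref{induction}.

\smallskip
In $B_1\times[-t_*,0]$ we have $\zeta=1+A/m$, $\vartheta\le\frac14$ and $G\le2\eps\omega\le\frac14A$. Dividing
\eqref{induction} by $r_j$ and letting $j\to\infty$ gives
\[
\zeta\,\partial_eu\le m+\tfrac34A=\zeta m-\tfrac14A .
\]
The proposition follows with $\eta:=\frac18r_0^{N+2p+1}$. \qed

\section{Continuity of the gradient}\label{S:cont}

\subsection{One step of the iteration}

\begin{lemma}\label{L:step}
There exist $\eps,\eta,\kappa\in(0,\frac14]$ and $R\ge8$, depending only on the $\data$, with
$\kappa^\sigma\le\frac12$ and $C_3R^{-\nu}\le\frac12\eps$, such that the following holds. If
$u\in\mathcal S(R,\omega,\eps,g)$ and $\int_{-2}^0g\le\eps\omega$, then the rescaling \eqref{scaling} at the origin
satisfies
\[
u_{\kappa,\lambda}\in\mathcal S(R,\omega',\eps,g'),\qquad\lambda\omega'=(1-\eta)\omega,\qquad
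\int_{-2}^0g'\dd t\le\frac1\lambda\int_{-2}^0g\dd t,
\]
for some $\lambda\in\{1,1-\eta\}$, $\omega'\in(0,1]$ and $g'$.
\end{lemma}

\begin{proof}
Fix $\hat r\le\min\{\bar r,\frac12\}$ with $C_2\hat r^\gamma\le\frac1{24N}$. Choose $\mu\in(0,1)$ with
$\mu\le\frac14\int\phi_o$, so small that every nonnegative $(2/\hat r)$-Lipschitz function on $B_{3/2}$ with integral
at most $\mu$ is at most $\frac1{24N}$ in $B_1$. Let $\eps,\eta,t_*,R_o$ be given by Proposition~\ref{P:exp}. We may
decrease $\eps$ and $\eta$ so that $\eps\le\frac1{24N}$ and $\eta\le c_o$. Let $R\ge R_o$ and
$Q_*:=B_{1/2}\times[-t_*,0]$. There are three cases.

\emph{Case 1: $\omega=1$, and for every unit vector $e$ there is $t_o\in[-1,0]$ with $\mathfrak m_e(t_o)\ge\mu$.}
Proposition~\ref{P:exp} gives $|Du|\le1-\eta$ in $Q_*$. We set $\lambda:=1-\eta$ and $\omega':=1$.

\emph{Case 2: $\omega=1$, and $\mathfrak m_e<\mu$ on $[-1,0]$ for some $e$.} At each such time, the function
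$1+\bt_{-\hat re}u/\hat r$ is an average of translates of $1-\partial_eu$. It is nonnegative and
$(2/\hat r)$-Lipschitz, and its integral over $B_{3/2}$ is at most $\mu$. So Proposition~\ref{P:descent} applies in the
direction $-e$, with $r_0=\hat r$ and $m=-1+\frac1{24N}$. It gives $\partial_eu\ge1-\frac1{8N}$ in $Q_*$, whence
\[
|Du-e|^2\le2-2\partial_eu\le c_o^2 .
\]
Choose an orthonormal basis with $e_i\cdot e=N^{-1/2}=2c_o$ for all $i$. Then $c_o\le\partial_{e_i}u\le1$ in $Q_*$, and
$(G_{1-\eta})$ holds there. We set $\lambda:=1$ and $\omega':=1-\eta$.

\emph{Case 3: $\omega<1$.} Fix $i$. If $\osc\partial_{e_i}u\ge\frac12\omega$ in $B_{2R}\times[-2,0]$, then
\[
\mathfrak m_{e_i}(0)+\mathfrak m_{-e_i}(0)\ge\tfrac12\omega\int\phi_o\dd x\ge2\mu\omega .
\]
So Proposition~\ref{P:exp} applies to $e_i$ or to $-e_i$, and $\osc_{Q_*}\partial_{e_i}u\le(1-\eta)\omega$. If
$\osc\partial_{e_i}u<\frac12\omega$, the same bound is trivial. We set $\lambda:=1$ and $\omega':=(1-\eta)\omega$.

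Now fix $R\ge R_o$ with $2^pC_3R^{-\nu}\le\frac14\eps$. Then fix $\kappa$ with
\[
2R\kappa\le\tfrac12,\qquad2^{p+1}\kappa^\sigma\le t_*,\qquad2^p\kappa^\nu\le\tfrac14 .
\]
In all three cases $u_{\kappa,\lambda}$ satisfies $(G_{\omega'})$ in $B_{2R}\times[-2,0]$. The function $u_{\kappa,1}$
solves $(E_{R/\kappa})$ and satisfies $(G_\omega)$ in $B_{2R/\kappa}$. We shorten its range to $R$ by
Lemma~\ref{L:range}, and then rescale by $\lambda$. By \eqref{scalef}, the new $g'$ obeys the stated bound, and the new
coefficient of $|z|^\theta$ is at most
\[
\lambda^{1-p}\big(\kappa^\nu\eps+C_3R^{-\nu}\big)\omega\le\tfrac12\eps\omega\le\eps\omega' .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{Thm} and Corollary~\ref{Cor}}
Let $u$ be normalized. The gradient bound is Proposition~\ref{P:lip}. Together with Lemma~\ref{L:loc}, it shows that
$u$ solves $(E_{1/8})$ in $U_{3/4}$ with
\[
|\delta f|\le C(1+\T(t))|z|+C|z|^\theta .
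\]
Fix $(x_1,t_1)\in U_{1/2}$, let $\eps,\eta,\kappa,R$ be as in Lemma~\ref{L:step}, and let $\rho\le\rho_o(\data)$ be
small. The rescaling $u_{\rho,\lambda_0}$ at $(x_1,t_1)$ solves $(E_{1/(8\rho)})$ and satisfies $(G_1)$ in
$B_{1/(4\rho)}\times[-2,0]$. We shorten its range to $R$. By \eqref{scalef} and Lemma~\ref{L:range}, the coefficient of
$|z|^\theta$ is then at most $C\rho^\nu+C_3R^{-\nu}\le\eps$. Thus $u_{\rho,\lambda_0}\in\mathcal S(R,1,\eps,g_0)$ with
\[
\int_{-2}^0g_0\dd t\le\mathfrak e:=C\int_{t_1-2\lambda_0^{2-p}\rho^\sigma}^{t_1}(1+\T)\dd t .
\]

We apply Lemma~\ref{L:step} repeatedly. After $j$ steps we have
\[
u_{\kappa^j\rho,\lambda_j}\in\mathcal S(R,\omega_j,\eps,g_j),\qquad\lambda_j\omega_j=(1-\eta)^j\lambda_0,\qquad
\int_{-2}^0g_j\dd t\le\frac{\lambda_0}{\lambda_j}\,\mathfrak e .
\]
A further step is possible if $\mathfrak e\le\eps(1-\eta)^j$. If step $j$ is reached, then the oscillation of $Du$ is at
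most $C(1-\eta)^j$ in
\[
B_{\kappa^j\rho}(x_1)\times\big(t_1-\lambda_j^{2-p}(\kappa^j\rho)^\sigma,t_1\big].
\]
Since $\lambda_j^{2-p}\ge2^{-j}\lambda_0^{2-p}$ and $\kappa^\sigma\le\frac12$, this cylinder contains
$Q_{c\kappa^{2j}\rho}$, where $Q_\varrho:=B_\varrho(x_1)\times(t_1-\varrho^\sigma,t_1]$. If the iteration stops at a step
$i<j$, then $(1-\eta)^i<\mathfrak e/\eps$, and we use the estimate of step $i$. In either case
\[
\osc_{Q_{c\kappa^{2j}\rho}}Du\le C(1-\eta)^j+C\mathfrak e\qquad\text{for all }j\ge0 .
\]

Given a small $\varrho$, define $\rho$ by $2\lambda_0^{2-p}\rho^\sigma=\frac12\varrho^{\sigma/2}$, so that $\rho$ is a
fixed multiple of $\sqrt\varrho$. Let $j$ be the largest integer with $2\varrho\le c\kappa^{2j}\rho$. Then
$\kappa^{2j}\le C\sqrt\varrho$, and we arrive at
\[
\osc_{Q_{2\varrho}}Du\le C\varrho^\beta+C\int_{t_1-\frac12\varrho^{\sigma/2}}^{t_1}\T\dd t,\qquad
\beta:=\min\Big\{\frac{\ln(1-\eta)}{4\ln\kappa},\frac\sigma2\Big\}.
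\]
The right-hand side tends to zero as $\varrho\to0$, uniformly in $(x_1,t_1)$. Hence $Du$ has a continuous representative
in $U_{1/2}$, which satisfies \eqref{modulus} for small $\varrho$. As $u$ is continuous, this representative is the
classical spatial gradient. For the remaining $\varrho$, estimate \eqref{modulus} follows from the gradient bound. Scaling
back proves Theorem~\ref{Thm}.

The first assertion of Corollary~\ref{Cor} follows from \eqref{modulus} and H\"older's inequality. For the second, take
$M:=2\|u\|_{L^\infty(B_R(x_o))}+(2R^{sp}\T)^{1/(p-1)}$, which we may assume to be positive. Then $S\T\le\frac12M$, so
\eqref{M} holds. The integral in \eqref{modulus} is at most $M\varrho^{\sigma/2}\le M\varrho^\beta$. \qed

\subsection{Proof of Proposition~\ref{Sharp}}\label{S:sharp}
Let $u$ be the solution of the Cauchy problem in $\R^N$ with datum $u_o(x)=(1-|x|)_+$, given by the gradient flow of the
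Gagliardo energy in $L^2(\R^N)$. This flow commutes with translations and is a contraction in $L^\infty$, see
\cite{Vaz}. Hence $|u|\le1$ and $|Du|\le1$.

Since $p-2>sp$, the integral defining $(-\Delta_p)^su$ converges absolutely, and
\[
|\bt_h(-\Delta_p)^su|\le C|h|\int_{\R^N}\frac{\min\{1,|z|\}^{p-2}}{|z|^{N+sp}}\dd z\le C|h| .
\]
Integrating the equation in time shows that $u(\cdot,t)-u_o$ is $Ct$-Lipschitz. Therefore
\[
u(x,t)\le u(0,t)-(1-Ct)|x|\qquad\text{for }|x|\le1,
\]
and $u(\cdot,t)$ is not differentiable at the origin for $t<1/C$. \qed

\end{document}
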